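\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\kk}{{\mathfrak k}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Inelasticity of two-soliton collisions for NLS\\ in dimensions $n\ge2$}
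\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in dimensions $n\ge2$ no solution of NLS is a pure two-soliton both as
$t\to-\infty$ and as $t\to+\infty$. The nonlinearity is energy subcritical and vanishes
faster than quadratically at zero, so the cubic equation in dimensions two and three is
included. There are no spectral assumptions, and the sizes, velocities, phases and impact
parameter are arbitrary.
\end{abstract}

\section{Introduction}

When $\beta$ has an attractive part, the nonlinear Schr\"odinger equation
\begin{equation}
i\partial_tu+\Delta u+\beta(|u|^2)u=0,\qquad x\in\R^n, \tag{NLS}
\end{equation}
carries standing waves $e^{i\kappa^2t}Q(x)$. Here $\kappa>0$, and $Q\in H^1$ is a positive
radial solution of
\begin{equation}
\Delta Q-\kappa^2Q+\beta(Q^2)Q=0, \tag{ENLS}
\end{equation}
see Berestycki, Lions~\cite{BL}. The symmetries of NLS turn each standing wave into a family
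of {\em solitons}
\begin{equation}\label{eq:sol}
R(t,x)=e^{i\Theta}Q(x-vt-x_0),\qquad
\Theta=\tfrac12v\cdot x-\tfrac14|v|^2t+\kappa^2t+\gamma .
\end{equation}
The number $\kappa$ is also the rate at which $Q$ decays in space.

Solitons that are far apart hardly interact, and much is known about them. Solutions that
converge exponentially to a prescribed sum of solitons with distinct velocities, in one
direction of time, were constructed by Merle~\cite{Me}, Martel, Merle~\cite{MM1}, and
C\^ote, Martel, Merle~\cite{CMM}. Their uniqueness was studied by C\^ote,
Friederich~\cite{CF}. Rodnianski, Schlag, Soffer~\cite{RSS1} and Perelman~\cite{P1} proved
that weakly interacting solitons in dimensions $n\ge3$ are asymptotically stable, under
assumptions on the spectra of the linearized operators. The theorem of~\cite{RSS1} also lets
fast solitons cross each other, and the outcome is a sum of solitons and a free wave. It does
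not say whether that free wave is really there.

This is the collision problem. For the cubic equation on the line collisions are
elastic~\cite{ZS}: two solitons come in, two solitons go out, and nothing else is left.
Without integrability one expects this never to happen, see the survey~\cite{Ma}. The
question also bears on soliton resolution, since an unending sequence of collisions is one of
the scenarios left open by Tao's compact attractor theorem~\cite{Tao}.

Inelasticity was proved by Martel and Merle for the quartic KdV equation, when one soliton is
very small~\cite{MM2} and when the two are nearly equal~\cite{MM3}. They also proved it for
the energy critical wave equation in dimension five~\cite{MM4}. That work is the closest to
ours in spirit. It reads off the emitted wave from the interaction of the solitons' tails long
before the collision, using their slow algebraic decay and finite speed of propagation.
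Neither tool exists for NLS. The results on NLS collisions that we know of are perturbative.
Perelman~\cite{P2} described the splitting of a small soliton by a large one on the line.
Abou Salem, Fr\"ohlich, Sigal~\cite{AFS} and Moutinho~\cite{Mo} showed that certain fast,
respectively slow, collisions are almost elastic. We know of no earlier proof that a
collision for NLS in dimension $n\ge2$ is inelastic.

In this paper we prove inelasticity for two solitons with arbitrary parameters, in every
dimension $n\ge2$. The solitons may be stable or unstable. We make no attempt to describe the
collision itself, and the argument does not need it.

The mechanism is as follows. Put the first soliton at rest. Let the second one, which has the
smaller decay rate $\kappa$, come in with velocity $v$. Long before the collision the first
soliton sits in the tail of the second. This tail is a superposition of plane waves
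$e^{i(k'\cdot x-k'^2t)}$ with complex momenta. Their energies $k'^2$ fill the vertical
half-line that starts at
\[
z_0=\big(\tfrac12|v|+i\kappa\big)^2 .
\]
The linearized Hamiltonian $\cH$ of the first soliton scatters these waves. Suppose now that
the collision emits nothing. Then the Fourier transform $\Phi(k)$ of the nonlinear source,
restricted to the characteristic paraboloid, vanishes. We show that $\Phi$ can be continued
to complex $k$ up to the energy $z_0$. There it has a branch cut, whose jump is an average of
the scattering amplitude of $\cH$. The cut is produced by the limit $t\to-\infty$, so nothing
that happens at finite times can cancel it. Hence the amplitude vanishes. By analyticity it
vanishes at high energy as well, and this contradicts the Born approximation. If $n=1$, the
half-line of energies collapses to a point and the argument breaks down, as it must.

The strategy is modeled on Aks's theorem~\cite{Aks} in quantum field theory, that scattering
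implies particle production. The continuation of a near-forward amplitude to high energy is
the device behind dispersion relations~\cite{Kh}. We treat exponential weights by solving
forward in time on one half of frequency space and backward on the other, as in Kenig, Ponce,
Vega~\cite{KPV}. The splitting into two channels in Section~\ref{sec:rate} follows the
analysis of charge transfer models in~\cite{RSS2}. The expansions along unstable directions
used there go back to Duyckaerts, Merle~\cite{DM} and Combet~\cite{Co}.

The paper is organized as follows.

{\bf Section 2} states the results and discusses the hypotheses.

{\bf Section 3} introduces the linearized Hamiltonian and shows that its scattering amplitude
does not vanish identically.

{\bf Section 4} finds the rate at which a two-soliton solution approaches its solitons.

{\bf Section 5} contains two lemmas on exponential weights for solutions that do not radiate.

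{\bf Section 6} estimates the source and continues the identity $\Phi=0$ to complex momenta.

{\bf Section 7} locates the branch cut and completes the proofs.

\section{Statement of results}\label{sec:results}

Let $n\ge2$, and let $\beta\in C^\infty((0,\infty))$ be real. We assume that
\begin{align}
|s^\ell\beta^{(\ell)}(s)|&\le C_\ell\,s^{\frac{p_0-1}2}
 &&\text{for }0<s\le1\text{ and all }\ell\ge0,\label{eq:b1}\\
|\beta(s)|+s|\beta'(s)|&\le C\,s^{\frac{p-1}2} &&\text{for }s\ge1,\label{eq:b2}
\end{align}
where $p_0>2$, $1<p\le p_0$ and $(n-2)p<n+2$. Throughout, $q=p+1$. Under these assumptions
NLS is locally well-posed in $H^1$, and it conserves mass, momentum and energy~\cite{Caz}.

\begin{defi}
A solution $u\in C((-\infty,T];H^1)$ is a {\em pure two-soliton at $-\infty$} if there are
solitons $R_1,R_2$ with velocities $v_1\ne v_2$, and a number $\eps>0$, such that
\[
\|u(t)-R_1(t)-R_2(t)\|_{H^1}\les e^{-\eps|t|}\qquad\text{as }t\to-\infty .
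\]
Pure two-solitons at $+\infty$ are defined in the same way.
\end{defi}

\begin{theorem}\label{thm:1}
Let $n\ge2$ and assume \eqref{eq:b1}, \eqref{eq:b2}. No solution $u\in C(\R;H^1)$ of NLS is a
pure two-soliton both at $-\infty$ and at $+\infty$.
\end{theorem}

The outgoing solitons need not be related to the incoming ones. The theorem therefore also
excludes deflection, or an exchange of mass, without radiation.

The second theorem assumes nothing about the future of the solution except boundedness.
Suppose that $n\ge3$, $p_0>1+\frac4n$, and that $u$ is bounded in $H^1$ for $t\ge0$. By
Duhamel's formula and the dispersive estimate, $e^{-it\Delta}u(t)$ has a weak limit $u_+$ as
$t\to+\infty$. We call $u_+$ the {\em radiation} of $u$.

\begin{theorem}\label{thm:2}
Let $n\ge3$ and assume \eqref{eq:b1}, \eqref{eq:b2} with $p_0>\max(2,1+\frac4n)$. Let
$u\in C(\R;H^1)$ be a bounded solution which is a pure two-soliton at $-\infty$. Label the
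solitons so that $\kappa_2\le\kappa_1$. Let $\omega$ be a unit vector making an angle less
than $\pi/3$ with $v_2-v_1$, and let
\[
c<\omega\cdot v_1+|v_2-v_1| .
\]
Then at least one of the following holds:
\begin{itemize}
\item[{\rm(i)}] $\limsup_{t\to+\infty}\|u(t)\|_{L^q(\omega\cdot x>ct)}>0$;
\item[{\rm(ii)}] $\hat u_+$ does not vanish almost everywhere on $\{2\omega\cdot k>c\}$.
\end{itemize}
In particular, $\limsup_{t\to+\infty}\|u(t)\|_{L^2(\omega\cdot x>ct)}>0$.
\end{theorem}

Unless $\omega$ is parallel to $v_2-v_1$, one can take $c$ larger than both
$\omega\cdot v_1$ and $\omega\cdot v_2$. So the collision ejects mass at velocities that
neither soliton had. No rate of convergence is required in the following consequence.

\begin{cor}\label{cor:3}
Let $u$ be as in Theorem~\ref{thm:2}.
\begin{itemize}
\item[{\rm(a)}] Suppose that $\|u(t)-\sum_{j=1}^JR_j^+(t)\|_{L^q}\to0$ as $t\to+\infty$, for
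some $J\ge0$ and some solitons $R_j^+$. Suppose that each of their velocities is at distance
less than $\frac12|v_2-v_1|$ from $v_1$ or from $v_2$. Then $u_+\neq0$.
\item[{\rm(b)}] Suppose that $\|Q_2\|_2\le\|Q_1\|_2$. Then $u$ is not asymptotic in $H^1$, as
$t\to+\infty$, to a sum of two solitons with profiles $Q_1,Q_2$ and distinct velocities.
\end{itemize}
\end{cor}

We now comment on the hypotheses.

{\bf The nonlinearity:}\ \ \ Theorem~\ref{thm:1} covers every energy subcritical power
$|u|^{p-1}u$ with $p>2$, and the saturable nonlinearity $\beta(s)=s/(1+s)$. Both theorems
cover the cubic equation in $\R^3$. They also cover
$\beta(s)=s^{(p-1)/2}s^m/(\theta+s^m)$ with $\theta,m>0$, $1<p<1+\frac4n$ and
$p+2m\ge2+\frac2n$ when $n\ge3$. These are of the type used in~\cite{RSS1}. If
$p<1+\frac4n$, all solutions are global and bounded in $H^1$. For solutions that are bounded
in $L^\infty$, condition \eqref{eq:b2} can be arranged by changing $\beta$ for large $s$.

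{\bf Spectral assumptions:}\ \ \ There are none. The linearized operators may have internal
modes, embedded eigenvalues, threshold resonances and unstable eigenvalues. We use only that
the profiles are positive and radial.

{\bf Limitations:}\ \ \ The cubic equation on the line shows that $n\ge2$ cannot be dropped
from Theorem~\ref{thm:1}. We do not treat $p_0\le2$, or three or more incoming solitons. The
proof gives no lower bound for the amount of radiation.

{\bf Notation:}\ \ \ We write
\[
F(u)=\beta(|u|^2)u,\qquad \cS=i\partial_t+\Delta,\qquad N(u)=\min(|u|^p,|u|^{p_0}),
\]
and $F'(u)$ for the real-linear differential of $F$. For $k\in\C^n$, the square
$k^2=k\cdot k$ is bilinear. The letter $\eps$ denotes a positive constant which may decrease
from line to line. On bounded sets one has $|F^{(m)}(u)|\les|u|^{p_0-m}$ for $u\ne0$ and all $m$.
Hence, for bounded $U$ and all $w$,
\begin{equation}\label{eq:taylor}
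|F(U+w)-F(U)-F'(U)w|\les|U|^{p_0-2}|w|^2\,1_{|w|\le1}+N(w).
\end{equation}
We use the dispersive estimate $\|e^{it\Delta}\|_{m'\to m}\les|t|^{-\alpha(m)}$ for
$2\le m<\infty$, where $\alpha(m)=n(\frac12-\frac1m)$. Note that $\alpha(q)<1$. We also use
that a bounded function of one frequency variable with bounded variation is a Fourier
multiplier on $L^m$, $1<m<\infty$. Its norm is controlled by its supremum and its variation.

\section{The linearized problem}\label{sec:lin}

Fix a profile $Q$ with decay rate $\kappa$, and let $G$ be the Green function of
$-\Delta+\kappa^2$. It is standard that $Q$ is smooth and bounded. By comparison, $Q$ lies
between constant multiples of $e^{-\kappa''|x|}$ and $e^{-\kappa'|x|}$ whenever
$\kappa'<\kappa<\kappa''$. Since $p_0>2$, variation of parameters in the radial equation
then gives
\begin{equation}\label{eq:tail}
Q(x)=c_QG(x)+O(e^{-2\kappa|x|})\quad\text{for }|x|\ge1,\qquad c_Q>0 .
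\end{equation}
In particular $Q\les e^{-\kappa|x|}$.

Let $R=e^{i\kappa^2t}Q$. For a scalar function $h(t,x)$ put
$\vec h=(e^{-i\kappa^2t}h,\,e^{i\kappa^2t}\bar h)$. The equation $\cS h+F'(R)h=g$ is
equivalent to $i\partial_t\vec h+\cH\vec h=\sigma_3\vec g$, where
$\sigma_3={\rm diag}(1,-1)$ and
\[
\cH=\cH_0+\cV,\qquad \cH_0=\sigma_3(\Delta-\kappa^2),\qquad
\cV=\begin{pmatrix}V_{\rm d}&V_{\rm o}\\-V_{\rm o}&-V_{\rm d}\end{pmatrix}.
\]
Here $V_{\rm o}=\beta'(Q^2)Q^2$ and $V_{\rm d}=\beta(Q^2)+V_{\rm o}$. Thus
$|\cV|\les e^{-(p_0-1)\kappa|x|}$, and $p_0-1>1$.

\begin{lemma}\label{lem:spec}
{\rm(i)} The operator $\nu+\cH$ is invertible for $\Im\nu>0$, except at finitely many points
$\nu=i\mu$ with $\mu>0$. These are poles of finite rank of the resolvent. We call these $\mu$
the {\em growth rates} of $Q$.

{\rm(ii)} Let $\mu>0$ and $Z\in H^2$. If $(i\mu+\cH)Z=O(e^{-\kappa'|x|})$ for some
$\kappa'>\kappa$, then $Z=O(e^{-\kappa''|x|})$ for some $\kappa''>\kappa$.
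\end{lemma}

\begin{proof}
By the analytic Fredholm theorem, the resolvent is meromorphic outside
$(-\infty,-\kappa^2]\cup[\kappa^2,\infty)$. It has no poles with $\Im\nu>\|\cV\|_\infty$. Let
$L_-=-\Delta+\kappa^2-\beta(Q^2)$ and $L_+=L_--2V_{\rm o}$. Since $L_-Q=0$ and $Q>0$, we have
$L_-\ge0$. Suppose that $(\nu+\cH)Z=0$ with $\nu\ne0$ and $Z\neq0$. Then $g=Z_1+Z_2$ and
$h=Z_1-Z_2$ satisfy $L_-h=\nu g$ and $L_+g=\nu h$. Hence
\[
\nu^2|\la g,h\ra|^2=\la L_+g,g\ra\la L_-h,h\ra\in\R .
\]
If $\la g,h\ra=0$, then $L_-h=0$, which forces $g=h=0$. So $\nu^2$ is real, and (i) follows.

For (ii), $Z$ is bounded by elliptic regularity. Hence $(i\mu+\cH_0)Z$ decays at a rate
larger than $\kappa$. The kernel of $(i\mu+\cH_0)^{-1}$ decays at the rate
$\Re\sqrt{\kappa^2\pm i\mu}>\kappa$.
\end{proof}

For a vector valued function $h$, put $\la k|h\ra=\int e^{-ik\cdot x}h_1(x)\,dx$. Define
\begin{equation}\label{eq:T}
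\cT(\nu)=\cV-\cV(\nu+\cH)^{-1}\cV,\qquad
T(k,k')=\Big\la k\,\Big|\,\cT(k^2+\kappa^2)\binom{e^{ik'\cdot x}}0\Big\ra .
\end{equation}
The function $T$ is holomorphic where $k^2+\kappa^2$ lies in the open first quadrant and
\begin{equation}\label{eq:conv}
|\Im k|,\quad|\Im k'|,\quad|\Im(k-k')|\ <\ (p_0-1)\kappa .
\end{equation}
Indeed, the first two inequalities put $e^{-ik\cdot x}\cV$ and $\cV e^{ik'\cdot x}$ in $L^2$.
The third makes the term without a resolvent converge. Let
$\Sigma=\{\eta\in\C^n:\eta^2=1\}$. The {\em scattering amplitude} is
\[
A(\zeta,\eta,\eta')=T(\zeta\eta,\zeta\eta'),\qquad \eta,\eta'\in\Sigma .
\]
Since $Q$ is radial, $A(\zeta,O\eta,O\eta')=A(\zeta,\eta,\eta')$ for all real rotations $O$.

\begin{prop}\label{prop:opaque}
Let $\zeta_0=a_0+ib_0$ with $a_0>0$ and $0<b_0\le\kappa$. Let $\omega,e$ be real unit vectors
with $|\omega-e|<1$. Then $A$ is holomorphic near $(\zeta_0,\omega,e)$ in
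$\C\times\Sigma\times\Sigma$, and it is not identically zero there.
\end{prop}

\begin{proof}
Consider the points $(a+ib_0,\eta,\eta')$ with $a>0$ and with real unit vectors
$\eta,\eta'$ such that $|\eta-\eta'|<1$. They form a connected set. On it \eqref{eq:conv}
holds, and $\nu=(a+ib_0)^2+\kappa^2$ lies in the open first quadrant. If $A$ vanished near
$(\zeta_0,\omega,e)$, it would therefore vanish on this whole set.

Fix $\xi\in\R^n$. Since $n\ge2$, for large $a$ there are real unit vectors with
$\eta-\eta'=\xi/a$. Let $a\to\infty$. Then $\Im\nu\to\infty$, so
$\|(\nu+\cH)^{-1}\|_{2\to2}\to0$. The $L^2$ norms of $e^{-ik\cdot x}\cV$ and
$\cV e^{ik'\cdot x}$ stay bounded. It follows that $\int e^{-i\xi\cdot x}V_{\rm d}\,dx=0$ for
all $\xi$, and so $V_{\rm d}=0$. This says that $(s\beta(s))'=0$ on the range of $Q^2$. Hence
$\beta(Q^2)=0$ and $\Delta Q=\kappa^2Q$, which is impossible.
\end{proof}

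\section{The rate of approach to the solitons}\label{sec:rate}

In this section $u$ is a pure two-soliton at $-\infty$, and all estimates are for
sufficiently negative $t$. Put
\[
\rho_j=e^{-\kappa_j|x-v_jt-x_j|},\qquad \lambda_0=\min(\kappa_1,\kappa_2)\,|v_1-v_2| .
\]
The interaction of the two solitons has size roughly $e^{\lambda_0t}$. If a soliton is
unstable, $u-R_1-R_2$ can be larger than this. We remove the larger terms first.

Let $R$ be one of the two solitons, written as in \eqref{eq:sol}. Let $\cE$ be the space of
finite sums of terms $t^\ell e^{\mu t}Z_{\ell\mu}(x)$. Here $\mu$ is a sum of one or more
growth rates of $Q$, and $Z_{\ell\mu}\in H^2$ is $O(e^{-\kappa'|x|})$ for some
$\kappa'>\kappa$. We call the numbers $\mu$ the exponents of the sum. A {\em correction} of
$R$ is a function
\[
U=e^{i\Theta}(Q+Z)(t,x-vt-x_0),\qquad Z\in\cE,
\]
whose error $E=\cS U+F(U)$ satisfies
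\begin{equation}\label{eq:err}
|E|\les e^{(\lambda_0+1)t}\rho^{p_0}.
\end{equation}
The soliton $R$ is a correction of itself, and it is the only one if $Q$ has no growth rates.
Every correction satisfies $|U-R|\les e^{\eps t}|R|$, with $\eps$ independent of $U$. A {\em
mode} is a function $M=e^{i\Theta}Z(t,x-vt-x_0)$ with $Z\in\cE$ that solves
$\cS M+F'(R)M=0$.

\begin{lemma}\label{lem:corr}
Let $\mu_*$ be the smallest growth rate of $Q$. Let $U$ be a correction, and let $M$ be a mode
whose exponents exceed $\lambda>0$. Then there is a correction $\tilde U$ with
$\|\tilde U-U-M\|_{H^1}\les e^{(\lambda+\mu_*)t}$.
\end{lemma}

\begin{proof}
We work in the rest frame of $R$. For $Z\in\cE$ we have $|Z|\les e^{\eps t}Q$, so Taylor's
formula applies to $F(Q+Z)$ to any order. The error of $U+M$ is thus a finite sum of terms
$t^\ell e^{\mu t}g(x)$ with $|g|\les Q^{p_0}$ and $\mu\le\lambda_0+1$, plus a remainder that
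obeys \eqref{eq:err}. Since $U$ is a correction and $M$ solves the linearized equation, all
these $\mu$ exceed $\lambda+\mu_*$.

The equation $(i\partial_t+\cH)Y=t^\ell e^{\mu t}g$ has the solution
\[
Y=\ell!\;\mathop{\rm Res}_{s=\mu}\,(s-\mu)^{-\ell-1}e^{st}(is+\cH)^{-1}g .
\]
This is $e^{\mu t}$ times a polynomial in $t$. Its coefficients decay at a rate larger than
$\kappa$, by Lemma~\ref{lem:spec}(ii) applied from the highest power of $t$ downward.
Symmetrizing, we may take $Y_2=\bar Y_1$. Adding such functions removes the terms with the
smallest exponent and changes only terms with larger exponents. There are finitely many
possible exponents up to $\lambda_0+1$, so the process ends.
\end{proof}

\begin{prop}\label{prop:rate}
There are corrections $U_1,U_2$ of $R_1,R_2$ such that
\[
\|u(t)-U_1(t)-U_2(t)\|_{L^q}\le C_\lambda e^{\lambda t}\qquad\text{for every }\lambda<\lambda_0 .
\]
\end{prop}

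\begin{proof}
For $\lambda>0$ let $Y_\lambda=e^{\lambda t}L^2(\R^{1+n})$ and
$X_\lambda=e^{\lambda t}L^2_tL^q_x$. Let
$\cG f(t)=i\int_{-\infty}^te^{i(t-s)\Delta}f(s)\,ds$. By the dispersive estimate, $\cG$ maps
$e^{\lambda t}L^2_tL^{q'}_x$ to $X_\lambda$. It is also bounded on $Y_\lambda$. Factor
$F'(R_j)=B_jA_j$ with $B_j=\rho_j^{1/2}$, so that $|A_j|\les\rho_j^{1/2}$. Put
$K_{jl}=A_j\cG B_l$. We call $\lambda$ {\em regular} if it is not a growth rate of $Q_1$ or
$Q_2$.

{\em Step 1: one soliton.} Pass to the rest frame of $R_j$, use the vector notation, and take
the Fourier--Laplace transform $\int e^{i\nu t}(\cdot)\,dt$ on the line $\Im\nu=\lambda$.
Then $I-K_{jj}$ is conjugate to multiplication by
\[
I+B_j^{-1}\cV(\nu+\cH_0)^{-1}B_j .
\]
This operator is invertible exactly when $\nu+\cH$ is. It tends to $I$ as
$|\Re\nu|\to\infty$, uniformly for $\Im\nu>0$, by the high energy bound for the weighted free
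resolvent~\cite{Ag}. So for regular $\lambda$, the operator $I-K_{jj}$ has a bounded inverse
$S_j^\lambda$ on $Y_\lambda$.

Let $\lambda<\lambda'$ be regular, and let $\psi\in Y_\lambda\cap Y_{\lambda'}$. Shifting the
contour gives
\begin{equation}\label{eq:shift}
S_j^\lambda\psi=S_j^{\lambda'}\psi+A_jM_j ,
\end{equation}
where the last term is the sum of the residues. It is annihilated by $I-K_{jj}$. Therefore
$M_j=\cG B_jA_jM_j$ solves the linearized equation, and it is a mode by
Lemma~\ref{lem:spec}(ii). The exponents of $M_j$ lie in $(\lambda,\lambda')$. It belongs to a
finite dimensional space and depends boundedly on $\psi$.

{\em Step 2: the channels decouple.} We claim that for $j\ne l$,
\begin{equation}\label{eq:dec}
\|1_{t<-T}K_{jl}\|_{Y_\lambda\to Y_\lambda}\to0\qquad\text{as }T\to\infty .
\end{equation}
Up to an error $O(e^{-\eps L})$, we may restrict to time lags at most $L$, and cut off $A_j$
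and $B_l$ at distance $L$ from their centers. On a time interval of length $2L$, the two
supports then stay in balls of a fixed radius. The distance between these balls is
$\gtrsim T$. Frequencies larger than $\Xi$ contribute $O_L(\Xi^{-1/2})$, by the local
smoothing estimate~\cite{CS}. The contribution of the smaller frequencies tends to zero as
$T\to\infty$, because their kernel decays in space. This proves \eqref{eq:dec}.

{\em Step 3: improving the rate.} Let $U_1,U_2$ be any corrections, and put $w=u-U_1-U_2$.
Then $\|w\|_{H^1}\les e^{\eps t}$. By \eqref{eq:taylor},
\begin{equation}\label{eq:weq}
w=\cG\big(F'(R_1)w+F'(R_2)w+f_2+f_3\big),
\end{equation}
where $f_3=F(U_1+U_2)-F(U_1)-F(U_2)+E_1+E_2$ and
$\|f_2\|_{q'}\les e^{\eps t}\|w\|_q$. Here $\eps$ does not depend on the corrections. Since
$|f_3|\les\rho_1\rho_2+|E_1|+|E_2|$, we have $\|f_3\|_{q'}\les e^{\lambda t}$ for every
$\lambda<\lambda_0$.

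Suppose that $w\in X_\lambda$ near $-\infty$, for a regular $\lambda$. Let
$\lambda'\in(\lambda,\lambda_0)$ be regular, with $\lambda'-\lambda\le\eps_*$. The constant
$\eps_*>0$ will be small and independent of $\lambda$ and of the corrections. Then
$w_0=\cG(f_2+f_3)$ belongs to $X_{\lambda'}$ near $-\infty$. Put $\phi_j=1_{t<-T}A_jw$. By
\eqref{eq:weq}, for $l\ne j$,
\[
(I-K_{jj})\phi_j=1_{t<-T}K_{jl}\phi_l+\psi_j,\qquad
\psi_j=1_{t<-T}A_jw_0-1_{t>-T}K_{jj}\phi_j .
\]
Note that $\psi_j\in Y_\lambda\cap Y_{\lambda'}$. So the functions
$\chi_j=(I-K_{jj})\phi_j\in Y_\lambda$ solve
\begin{equation}\label{eq:fix}
\chi_j=1_{t<-T}K_{jl}S_l^\lambda\chi_l+\psi_j .
\end{equation}

For large $T$, \eqref{eq:fix} is a contraction on $Y_\lambda$, by \eqref{eq:dec}. It is also a
contraction on $Y_\lambda\cap Y_{\lambda'}$. To see this, insert \eqref{eq:shift}. The term
with $S_l^{\lambda'}$ is small by \eqref{eq:dec}. The other term is
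$1_{t<-T}K_{jl}A_lM_l=1_{t<-T}A_jM_l$. The factors $A_j$ and $M_l$ are localized at different
solitons, so the $L^2$ norm of their product is $O(e^{(\lambda+2\eps_*)t})$ if $\eps_*$ is
small. Hence this term is also small in $Y_{\lambda'}$ for large $T$.

By uniqueness, $\chi_j\in Y_\lambda\cap Y_{\lambda'}$. Now \eqref{eq:shift} and
\eqref{eq:weq} show that $w-M_1-M_2\in X_{\lambda'}$ near $-\infty$, for some modes $M_j$
with exponents in $(\lambda,\lambda')$. We take $\eps_*$ smaller than all growth rates. By
Lemma~\ref{lem:corr} we can then absorb the modes into new corrections, after which
$w\in X_{\lambda'}$.

We start from $U_j=R_j$ and a small $\lambda$. After finitely many steps all growth rates
below $\lambda_0$ have been passed, and the corrections no longer change. Thus
$w\in X_\lambda$ near $-\infty$ for all $\lambda\in(0,\lambda_0)$.

{\em Step 4: the pointwise bound in time.} By \eqref{eq:weq}, the function
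$h(t)=e^{-\lambda t}\|w(t)\|_q$ satisfies $h\les\kk*(h+1)$, where
$\kk(t)=1_{t>0}\,t^{-\alpha(q)}e^{-\lambda t}$. This kernel is in $L^1\cap L^s$ for some
$s>1$. Finitely many applications of Young's inequality take $h$ from $L^2$ to $L^\infty$.
\end{proof}

\section{Exponential weights}\label{sec:weights}

Fix a unit vector $\omega$, and put $y=\omega\cdot x$ and $D=-i\,\omega\cdot\nabla$. Let
\[
\|g\|_*=\sup_t\|g(t)\|_{L^1\cap L^{q'}} .
\]
In this section $w\in C(\R;H^1)$ is bounded and $\cS w=-f$. The first lemma turns the absence
of radiation into a small amount of exponential decay.

\begin{lemma}\label{lem:front}
Suppose that $|f|\le g+CN(w)$ with $\|e^{\eps(|t|+|x|)}g\|_*<\infty$. Suppose also that
$\|w(t)\|_{H^1}\les e^{\eps t}$ for $t\le0$, and that one of the following holds:
\begin{itemize}
\item[{\rm(a)}] $\|w(t)\|_{H^1}\les e^{-\eps t}$ for $t\ge0$;
\item[{\rm(b)}] $n\ge3$, $p_0>1+\frac4n$, $\|w(t)\|_{L^q(y>0)}\to0$ as $t\to+\infty$, and the
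weak limit $w_+$ of $e^{-it\Delta}w(t)$ satisfies $\hat w_+=0$ on $\{\omega\cdot k>0\}$.
\end{itemize}
Then for each $\delta_0>0$ we have $\sup_t\|e^{by-\lambda t}w(t)\|_q<\infty$ for all
sufficiently small $(b,\lambda)$ with $b>0$ and $\lambda\ge\delta_0b$.
\end{lemma}

\begin{proof}
In case (a) put
\[
\cX=L^q,\qquad\cX'=L^{q'},\qquad\kk(\tau)=|\tau|^{-\alpha(q)},\qquad h(s)=e^{-\eps|s|},
\]
and $w_+=0$. In case (b) choose $r>\frac{2n}{n-2}$ with $(p_0-1)\frac r{r-2}>2$, and put
\[
\cX=L^q+L^r,\qquad\cX'=L^{q'}\cap L^{r'},\qquad
\kk(\tau)=\min(|\tau|^{-\alpha(q)},|\tau|^{-\alpha(r)}),\qquad h=1 .
\]
In both cases $\|e^{i\tau\Delta}\|_{\cX'\to\cX}\les\kk(\tau)$, and $\kk*h$ is bounded.

There is $\gamma>0$ such that, for every measurable set $S$,
\begin{equation}\label{eq:super}
\|N(w(s))1_S\|_{\cX'}\les h(s)\,\|w(s)1_S\|_\cX^{1+\gamma}.
\end{equation}
In case (a) this follows from $N(w)\le|w|^p$. In case (b) put $P=N(w)/|w|$. For
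$\frac r{r-2}\le m\le\frac q{q-2}$ we have $P^m\le|w|^{m_1}+|w|^q$, with some
$m_1\in(2,q]$. Interpolation with the $L^2$ bound on $w$ gives
$\|P1_S\|_m\les\|w1_S\|_\cX^\gamma$. Now \eqref{eq:super} follows from H\"older's inequality.

For $\Lambda\ge1$ and $t\ge-\Lambda$ define
\[
\Gamma_\Lambda(t)=2\sqrt{\Lambda(t+2\Lambda)},\qquad
m(\Lambda)=\sup_{t\ge-\Lambda}\|w(t)1_{y>\Gamma_\Lambda(t)}\|_\cX .
\]
The hypotheses imply that $m(\Lambda)\to0$ as $\Lambda\to\infty$. Fix $\eps_1>0$ such that
$\varrho=(1+\eps_1)^2<1+\gamma$. We claim that
\begin{equation}\label{eq:rec}
m(\varrho\Lambda)\le Ce^{-\eps\Lambda}+Cm(\Lambda)^{1+\gamma}.
\end{equation}
For $t\le-\Lambda$ the required bound follows from the decay of $w$ in time. So let
$t\ge-\Lambda$. It suffices to estimate $w(t)$ on the set
$\{y>(1+\eps_1)\Gamma_\Lambda(t)\}$.

Put $T=t+2\Lambda$ and $\delta=\sqrt{\Lambda/T}$. Thus $\delta$ is the slope of
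$\Gamma_\Lambda$ at $t$. Define
\[
\vartheta_\pm(a)=\sqrt{T/\pi}\int_{\pm\xi>0}e^{-T(a-\xi)^2}d\xi,\qquad
\Pi_\pm=\vartheta_\pm(D-\delta/2).
\]
Then $\Pi_++\Pi_-=I$, and Duhamel's formula in the two directions of time gives
\begin{equation}\label{eq:two}
w(t)=i\int_{-\infty}^t\Pi_-e^{i(t-s)\Delta}f(s)\,ds
-i\int_t^\infty\Pi_+e^{i(t-s)\Delta}f(s)\,ds+\Pi_+e^{it\Delta}w_+ .
\end{equation}
By the assumption on $\hat w_+$, the last term is $O(e^{-T\delta^2/4})=O(e^{-\Lambda/4})$ in
$H^1$. The times $s\le-\Lambda$ contribute $O(e^{-\eps\Lambda})$. For $s\ge-\Lambda$ we have
$\Gamma_\Lambda(s)\ge2\Lambda$. So by \eqref{eq:super}, the part of $f(s)$ in
$\{y>\Gamma_\Lambda(s)\}$ contributes $O(e^{-\eps\Lambda}+m(\Lambda)^{1+\gamma})$.

It remains to treat the part of $f(s)$ in $\{y<\Gamma_\Lambda(s)\}$. Let $\tau=t-s$, so that
$\Pi_\pm$ occurs when $\pm\tau<0$. For $b>0$, the function
$\vartheta_\pm(a+ib)e^{2ab\tau}$ is the convolution of
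\[
1_{\pm a>0}\,e^{2ab\tau}\qquad\text{with}\qquad\sqrt{T/\pi}\,e^{-T(a+ib)^2+2ab\tau}.
\]
The first factor has variation $2$. The second has $L^1$ norm $e^{b^2(T+\tau^2/T)}$.
Conjugating by $e^{by}$ in the frame that moves with velocity $\delta\omega$, we obtain
\begin{equation}\label{eq:ker}
\big\|1_{y>y_0+\delta\tau+d}\;\Pi_\pm e^{i\tau\Delta}\,1_{y<y_0}\big\|_{\cX'\to\cX}
\les\kk(\tau)\,e^{b^2(T+\tau^2/T)-bd}.
\end{equation}
We use this with $y_0=\Gamma_\Lambda(s)$. Writing $\sigma=1-\tau/T>0$, the relevant distance
is
\[
d=(1+\eps_1)\Gamma_\Lambda(t)-\delta\tau-\Gamma_\Lambda(s)
=\delta T\big(2\eps_1+(\sqrt\sigma-1)^2\big)\ge\eps_2\,\delta\,(T+|\tau|),
\]
where $\eps_2>0$ depends only on $\eps_1$. Choose $b=\frac12\eps_2\delta T/(T+|\tau|)$. The
exponent in \eqref{eq:ker} is then at most $-\eps_2^2\Lambda/4$. Since
$\|f(s)\|_{\cX'}\les h(s)$, this proves \eqref{eq:rec}.

Choose $\eta>0$ with $C\eta^\gamma\le\frac12$. Then choose $\Lambda_0$ large and $\mu>0$
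small, so that $m(\Lambda_0)\le\eta e^{-\mu\Lambda_0}$ and
$Ce^{-\eps\Lambda}\le\frac12\eta e^{-\mu\varrho\Lambda}$ for $\Lambda\ge\Lambda_0$. By
\eqref{eq:rec} and induction, $m(\Lambda)\le\eta e^{-\mu\Lambda}$ for
$\Lambda=\varrho^i\Lambda_0$. Interpolation with the $L^2$ bound gives the same estimate in
$L^q$, with a smaller $\mu$.

For $t\ge0$ we have $\Gamma_\Lambda(t)\le\delta_0t+C\Lambda$, and for $-\Lambda\le t\le0$ we
have $\Gamma_\Lambda(t)\le3\Lambda$. Hence, for all $L\ge0$,
\[
\|w(t)\|_{L^q(y>\delta_0t+L)}\les e^{-\eps L}\quad(t\ge0),\qquad
\|w(t)\|_{L^q(y>L)}\les e^{-\eps(L+|t|)}\quad(t\le0).
\]
Together with the unweighted bounds on $w$, these imply the lemma.
\end{proof}

Once $w$ tolerates some exponential weight, it tolerates all the weights that $f$ does.

\begin{lemma}\label{lem:carl}
Let $\cD\subset\{(b,\lambda):b>0\}$ be open and convex. Suppose that
$\sup_t\|e^{by-\lambda t}f\|_{q'}<\infty$ for $(b,\lambda)\in\cD$. Suppose also that
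$\sup_t\|e^{by-\lambda t}w\|_q<\infty$ on a nonempty open subset $\cD_0$ of $\cD$. Then
\[
\sup_t\|e^{by-\lambda t}w(t)\|_{L^2\cap L^q}<\infty\qquad\text{for all }(b,\lambda)\in\cD .
\]
Moreover, if $(\Im\zeta,\Im\zeta^2)\in\cD$, then
\begin{equation}\label{eq:Phi}
\Phi(k):=\iint e^{-ik\cdot x+ik^2t}f(t,x)\,dx\,dt=0,\qquad k=\zeta\omega+\xi,
\end{equation}
as a distribution in the real variable $\xi\in\omega^\perp$.
\end{lemma}

\begin{proof}
Since $\cD$ and $\cD_0$ are open, the weighted functions in the hypotheses decay
exponentially in $|t|+|y|$. Write $x=y\omega+x'$, and let $\varphi(x')$ be a Schwartz
function. Put
\[
\tilde f(t,\zeta)=e^{it\zeta^2}\int e^{-i\zeta y}f(t,x)\,
\overline{(e^{it\Delta'}\varphi)(x')}\,dx ,
\]
and define $\tilde w$ in the same way. The set of $\zeta$ with
$(\Im\zeta,\Im\zeta^2)\in\cD$ is homeomorphic to $\cD$, hence connected. The function
$\int_\R\tilde f\,dt$ is holomorphic there. On the part that corresponds to $\cD_0$ we have
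$\partial_t\tilde w=i\tilde f$, and $\tilde w\to0$ as $t\to\pm\infty$. So
$\int_\R\tilde f\,dt=0$ on the whole set. This is \eqref{eq:Phi}.

For $(b,\lambda)\in\cD$ define $w_{b,\lambda}$ by
\[
e^{by-\lambda t}w_{b,\lambda}(t)
=i\int_\R m_{t-s}(D)\,e^{i(t-s)(\Delta+b^2)}\big(e^{by-\lambda s}f(s)\big)\,ds,
\]
where $m_\tau(a)={\rm sign}(\tau)\,e^{(2ab-\lambda)\tau}\,1_{(2ab-\lambda)\tau<0}$. These
multipliers have uniformly bounded variation. The dispersive estimate therefore bounds the
left side in $L^q$, uniformly in $t$. The square of its $L^2$ norm is at most
\[
C\iint|s-s'|^{-\alpha(q)}\|e^{by-\lambda s}f(s)\|_{q'}\|e^{by-\lambda s'}f(s')\|_{q'}\,ds\,ds'
<\infty .
\]
Both bounds are locally uniform in $(b,\lambda)$.

On the line $\Im\zeta=b$, the transform $\tilde w_{b,\lambda}(t,\zeta)$ equals
\[
i\int_{-\infty}^t\tilde f\,ds\quad\text{if }\Im\zeta^2<\lambda,\qquad
-i\int_t^\infty\tilde f\,ds\quad\text{if }\Im\zeta^2>\lambda .
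\]
By \eqref{eq:Phi} these two expressions agree when $(\Im\zeta,\Im\zeta^2)\in\cD$. So they
define a single holomorphic function in the strip where $\Im\zeta$ lies in the projection of
$\cD$ to the $b$ axis. This function does not depend on $\lambda$, and it has locally uniform
$L^2$ bounds on horizontal lines. By the Paley--Wiener theorem, $w_{b,\lambda}$ is
independent of $(b,\lambda)$. On $\cD_0$ it equals $w$.
\end{proof}

\section{Estimates for the source}\label{sec:source}

We now suppose that one of the two theorems fails for a solution $u$. Using the symmetries,
we arrange that
\[
R_1=e^{i\kappa_1^2t}Q_1(x),\qquad v_2=v=|v|e,\qquad\kappa:=\kappa_2\le\kappa_1 .
\]
Thus $\lambda_0=\kappa|v|$. There are two cases.

{\bf Case A:}\ \ \ $u$ is also a pure two-soliton at $+\infty$. We mark the outgoing
quantities with a superscript $+$. After reversing time and relabeling if necessary, $\kappa$
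is the smallest of the four decay rates. We take $\omega=e$.

The velocity of the center of mass is conserved. It is a strict convex combination of $0$ and
$v$, and also a convex combination of $v_1^+$ and $v_2^+$. So we can label the outgoing
solitons so that $e\cdot v_1^+<|v|$. It follows that
\begin{equation}\label{eq:out}
\kappa(e\cdot v_1^+-|v|)<0,\qquad
\kappa(e\cdot v_2^+-|v|)<\kappa|v_2^+-v_1^+|\le\lambda_0^+ .
\end{equation}

{\bf Case B:}\ \ \ $u$, $\omega$ and $c$ are as in Theorem~\ref{thm:2}, and both (i) and (ii)
fail. In the present frame, $c<|v|$.

\smallskip
In both cases $|\omega-e|<1$, or equivalently $\omega\cdot e>\frac12$.

Take $U_1,U_2$ from Proposition~\ref{prop:rate}. Translate time so that the estimates of
Section~\ref{sec:rate} hold for $t\le1$. Let $\theta(t)$ be smooth, equal to $1$ for $t\le0$
and to $0$ for $t\ge1$. In Case A, let $U_1^+,U_2^+$ be the corrections at $+\infty$ obtained
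by time reversal. Let $\theta_+(t)$ be smooth, equal to $0$ for $t\le T$ and to $1$ for
$t\ge T+1$, where $T$ is large. In Case B put $\theta_+=0$ and $T=0$. Define
\[
w=u-\theta(U_1+U_2)-\theta_+(U_1^++U_2^+),\qquad f=-\cS w .
\]
We define $f_0$ by the decomposition
\begin{equation}\label{eq:f}
f=1_{t<0}F'(R_1)(R_2+w)+f_1+f_0,\qquad
f_1=i\theta'(U_1+U_2)+i\theta_+'(U_1^++U_2^+).
\end{equation}

The weight that matters is
\[
\cW=e^{\kappa y-\lambda_0t}.
\]
It is the modulus of $e^{-ik\cdot x+ik^2t}$ at $k=\zeta_0\omega$, where
$\zeta_0=\frac12|v|+i\kappa$. We call a function $g$ {\em critical} if
$\|e^{-\eps(|t|+|y|)}\cW g\|_*<\infty$ for all $\eps>0$. We call it {\em negligible} if
$\|e^{\eps(|t|+|y|)}\cW g\|_*<\infty$ for some $\eps>0$. Negligible functions are critical. By
H\"older's inequality, a weighted geometric mean of a critical function and a negligible one
is negligible, provided the latter has a positive exponent.

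\begin{lemma}\label{lem:source}
{\rm(i)} We have $|f|\le g+CN(w)$, where $g$ is critical and
$\|e^{\eps(|t|+|x|)}g\|_*<\infty$.

{\rm(ii)} If $N(w)$ is negligible, then so is $f_0$.

{\rm(iii)} For $t\le0$ and every $\lambda<\lambda_0$, we have
$\|f_0(t)\|_{q'}\les e^{\lambda t}$.
\end{lemma}

\begin{proof}
{\em Negative times.} For $t\le0$ put $U=U_1+U_2$. Then
\begin{align*}
f_0={}&\big[F(U)-F(U_1)-F(U_2)-F'(U_1)U_2\big]+\big[F'(U_1)U_2-F'(R_1)R_2\big]\\
&+\big[F'(U)-F'(R_1)\big]w+\big[F(U+w)-F(U)-F'(U)w\big]+E_1+E_2 .
\end{align*}
Let $\varsigma=\min(1,p_0-2)$. The first bracket is $O(\rho_1^{p_0-2}\rho_2^2)$ where
$\rho_2\le\rho_1$, and it is $O(\rho_1\rho_2^{p_0-1})$ where $\rho_1\le\rho_2$. So it is
$O(\rho_1\rho_2^{1+\varsigma})$ everywhere. With \eqref{eq:taylor} and \eqref{eq:err}, we get
\begin{equation}\label{eq:f0}
\begin{split}
|f_0|\les{}&\rho_1\rho_2^{1+\varsigma}+e^{\eps t}\rho_1^{p_0-1}(\rho_2+|w|)
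+\rho_2^{p_0-1}|w|+\rho_1^{p_0-2}\rho_2|w|\\
&+\sum_{j=1,2}\Big(e^{(\lambda_0+1)t}\rho_j^{p_0}+\rho_j^{p_0-2}|w|^21_{|w|\le1}\Big)+N(w).
\end{split}
\end{equation}
Together with Proposition~\ref{prop:rate}, this gives (iii).

Since $\kappa\le\kappa_1$ and $\omega\cdot e>\frac12$, we have for $t\le0$
\[
\cW\rho_1\les e^{\lambda_0|t|},\qquad
\cW\rho_2\les e^{\lambda_0|t|/2},\qquad
\cW\rho_2\les e^{\kappa|\omega-e||x|}.
\]
The last bound uses $|x-vt|\ge e\cdot x-|v|t$, and it implies that
$\cW\rho_1\rho_2\les e^{-\eps|x|}$. From these inequalities and Proposition~\ref{prop:rate}
we read off the following.
\begin{itemize}
\item The functions $\rho_1^{p_0-1}\rho_2$ and $\rho_1^{p_0-1}|w|$ are critical. Their
weighted versions decay exponentially in $|x|$, so their products with $e^{\eps t}$ are
negligible.
\item The functions $\rho_1\rho_2^{1+\varsigma}$, $\rho_2^{p_0-1}|w|$ and
$e^{(\lambda_0+1)t}\rho_j^{p_0}$ are negligible.
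\item The function $\rho_1^{p_0-2}\rho_2|w|$ is a geometric mean of $\rho_1^{p_0-1}|w|$ and
$\rho_2^{p_0-1}|w|$. Hence it is negligible.
\item The function $\rho_j^{p_0-2}|w|^21_{|w|\le1}$ is bounded by a geometric mean of
$\rho_j^{p_0-1}|w|$ and $N(w)$. Hence it is bounded by their sum, and it is negligible if
$N(w)$ is.
\end{itemize}

{\em Intermediate times.} For $0\le t\le T+1$ we have $|f_1|\les e^{-\kappa|x|}$, which is
critical. We also have $|f_0|\les e^{-p_0\kappa|x|}+N(w)$, and the first term is negligible.

{\em Large times.} Let $t\ge T+1$. In Case B we have $|f|=|F(w)|\les N(w)$. In Case A,
\[
|f|\les\rho_1^+\rho_2^+
+\sum_{j=1,2}\Big((\rho_j^+)^{p_0-1}|w|+e^{-(\lambda_0^++1)t}(\rho_j^+)^{p_0}\Big)+N(w).
\]
Since $\kappa\le\kappa_j^+$, we have $\cW\rho_j^+\les e^{\kappa(e\cdot v_j^+-|v|)t}$. By
\eqref{eq:out} and Proposition~\ref{prop:rate} at $+\infty$, all terms other than $N(w)$ are
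negligible.

Let $g$ be the sum of all the bounds above for the terms of \eqref{eq:f}, leaving out $N(w)$.
Each summand decays exponentially in $|t|$ and is exponentially localized near a straight
line. Hence $\|e^{\eps(|t|+|x|)}g\|_*<\infty$ for small $\eps$.
\end{proof}

\begin{prop}\label{prop:zero}
The function $f_0$ is negligible. There is an open set $\cD_1$ containing the segment
$\{s(\kappa,\lambda_0):0<s<1\}$ with the following property. If
$(\Im\zeta,\Im\zeta^2)\in\cD_1$ and $\xi\in\omega^\perp$ is real, then the integral
$\Phi(\zeta\omega+\xi)$ in \eqref{eq:Phi} converges absolutely and equals zero.
\end{prop}

\begin{proof}
Write $P_s=s(\kappa,\lambda_0)$. By Lemma~\ref{lem:source}(i) and interpolation,
$\|e^{by-\lambda t}g\|_*<\infty$ for $(b,\lambda)$ near any $P_s$ with $0<s<1$.

In Case A we apply Lemma~\ref{lem:front}(a). In Case B we apply Lemma~\ref{lem:front}(b) in
the frame moving with velocity $c\,\omega$, and we recall that $c<|v|=\lambda_0/\kappa$. In
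both cases, $\sup_t\|e^{by-\lambda t}w\|_q<\infty$ near $P_s$ for all small $s>0$.

Let $\cD$ be the interior of the convex set of those $(b,\lambda)$ with $b>0$ and
$\sup_t\|e^{by-\lambda t}f\|_{q'}<\infty$. Suppose that the weighted bound on $w$ holds near
$P_s$ for all $s\in(0,s_0)$. Since $N(w)\le|w|^p$ and $pq'=q$, the set $\cD$ then contains
$P_s$ for $0<s<\min(1,ps_0)$. By Lemma~\ref{lem:carl}, the bound on $w$ holds in $L^2\cap L^q$
near all these points. Since $p>1$, after finitely many steps it holds near $P_s$ for every
$s\in(0,1)$.

Let $m=\max(p,2)$, so that $2\le m\le q$ and $N(w)\le\min(|w|^p,|w|^m)$. The bounds on $w$
near $P_{s/p}$ and $P_{s/m}$ give $\|e^{by-\lambda t}N(w)\|_*<\infty$ near $P_s$, for
$0<s\le1$. Taking $s=1$, we see that $N(w)$ is negligible, and therefore so is $f_0$. For
$s<1$ the integral $\Phi$ converges absolutely and is continuous in $\xi$. It vanishes by
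\eqref{eq:Phi}.
\end{proof}

\section{The branch cut}\label{sec:cut}

We keep the assumptions of Section~\ref{sec:source} and derive a contradiction. The objects
$\cH$, $\cV$, $\cT$, $T$, $A$ and the vector notation now refer to the soliton $R_1$.

\subsection{Reduction to the scattering of the tail}

Let $\Omega$ be a small disc centered at $z_0=\zeta_0^2$. Its radius will be decreased
finitely many times. Fix a small real $\xi\in\omega^\perp$, and for $z\in\Omega$ put
\[
k=k(z)=\sqrt{z-|\xi|^2}\;\omega+\xi,\qquad\nu=z+\kappa_1^2 ,
\]
with the square root near $\zeta_0$. Then $k^2=z$. At $z=z_0$ we have
\begin{equation}\label{eq:nu}
\Re\nu=\tfrac14|v|^2-\kappa^2+\kappa_1^2>0,\qquad\Im\nu=\lambda_0>0 .
\end{equation}
So $\nu+\cH$ is invertible for $z\in\Omega$, by Lemma~\ref{lem:spec}.

By Proposition~\ref{prop:zero}, for all small $\xi$ the function $\Phi(k(z))$ vanishes on a
nonempty open set $\Omega_0\subset\Omega\cap\{\Im z<\lambda_0\}$. For two functions on
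$\Omega_0$, we write $\Psi_1\approx\Psi_2$ if their difference extends meromorphically to
$\Omega$.

Insert \eqref{eq:f} into $\Phi$. The contribution of $f_0$ is holomorphic in $\Omega$, because
$f_0$ is negligible. The term $f_1$ has compact support in time. For each profile $Q$ that
occurs in it, the Fourier transform
\[
\hat Q(\cdot)=\frac{\widehat{F(Q)}(\cdot)}{(\cdot)^2+\kappa_Q^2}
\]
is meromorphic in a tube of width $p_0\kappa_Q>\kappa$. The other terms in the corrections
decay at a rate larger than $\kappa$. So the contribution of $f_1$ is meromorphic in $\Omega$.
With the notation $h^\sharp(\nu)=\int_{-\infty}^0e^{i\nu t}\vec h(t)\,dt$, we obtain
\begin{equation}\label{eq:red1}
0\approx\big\la k\,\big|\,\cV(R_2^\sharp+w^\sharp)\big\ra .
\end{equation}

For $t<0$ we have $\cS w+F'(R_1)w=-F'(R_1)R_2-f_0$. For $0<\Im\nu<\lambda_0$,
Proposition~\ref{prop:rate} gives $w^\sharp\in L^q$, and
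\[
(\nu+\cH)w^\sharp=-\cV R_2^\sharp-\sigma_3f_0^\sharp-i\vec w(0).
\]
The right side is in $H^{-1}$. Also, $\nu+\cH$ is injective on $L^q$, because an $L^q$
solution of the homogeneous equation lies in $H^2$. So we may invert $\nu+\cH$.

Interpolate between Lemma~\ref{lem:source}(iii) and the negligibility of $f_0$. For each small
$\delta>0$ this gives $\delta'>0$ such that
\[
\|e^{-\delta\la x\ra}f_0(t)\|_{q'}\les e^{(\lambda_0+\delta')t}\qquad\text{for }t\le0 .
\]
Hence $f_0^\sharp$ is holomorphic for $z$ near $z_0$, with values in
$e^{\delta\la x\ra}H^{-1}$. Conjugation by $e^{\delta\la x\ra}$ changes $\cH$ by $O(\delta)$ as
a map from $H^1$ to $H^{-1}$. So for small $\delta$, the resolvent $(\nu+\cH)^{-1}$ maps
$e^{\delta\la x\ra}H^{-1}$ holomorphically to $e^{\delta\la x\ra}H^1$. Finally,
$e^{\delta\la x\ra}e^{-ik\cdot x}\cV\in L^2$, because $(p_0-1)\kappa_1>\kappa$. Therefore
$f_0^\sharp$ and $\vec w(0)$ contribute holomorphic terms to \eqref{eq:red1}. By
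\eqref{eq:T}, what is left is
\begin{equation}\label{eq:red2}
0\approx\big\la k\,\big|\,\cT(\nu)R_2^\sharp\big\ra .
\end{equation}
The solution $u$ no longer appears in this relation.

\subsection{The jump across the cut}

Let $G$ be the Green function of $-\Delta+\kappa^2$. For $e\cdot x>0$ it has the plane wave
expansion
\[
G(x)=\frac1{(2\pi)^{n-1}}\int_{e^\perp}
\frac{e^{i\chi\cdot x-\sqrt{\kappa^2+|\chi|^2}\;e\cdot x}}{2\sqrt{\kappa^2+|\chi|^2}}\,d\chi .
\]
Fix a small $\sigma_0>0$, and let $\kappa'=\sqrt{\kappa^2+\sigma_0^2}$. Restricting the
integral to $|\chi|<\sigma_0$ makes an error $O(e^{-\kappa'e\cdot x})$ for $e\cdot x\ge1$. For
$e\cdot x\le1$, both $Q_2$ and the restricted integral are $O(e^{-\kappa'e\cdot x})$. By
\eqref{eq:tail} and \eqref{eq:sol} it follows that, on all of $\R^{1+n}$,
\begin{equation}\label{eq:weyl}
R_2=\int_{|\chi|<\sigma_0}d(\chi)\,e^{i(k'\cdot x-k'^2t)}\,d\chi
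+O\big(e^{-\kappa'(e\cdot x-|v|t)}\big).
\end{equation}
Here $d$ is smooth, $d(0)\ne0$, and
\[
k'=k'(\chi)=\Big(\tfrac12|v|+i\sqrt{\kappa^2+|\chi|^2}\Big)e+\chi .
\]
The energy depends only on $\sigma=|\chi|$:
\[
k'^2=z(\sigma):=\tfrac14|v|^2-\kappa^2+i|v|\sqrt{\kappa^2+\sigma^2},\qquad z(0)=z_0 .
\]

We have $|\omega-e|<1$ and $\kappa<(p_0-1)\kappa_1$. So if $\sigma_0$, $\xi$ and $\Omega$ are
small, the inequalities \eqref{eq:conv} for the profile $Q_1$ hold for $k$ and $k'$. They also
hold with $\kappa'e$ in place of $\Im k'$. We shrink $\Omega$ so that $\Im z<\kappa'|v|$ on it.

Now insert \eqref{eq:weyl} into \eqref{eq:red2}. The error term gives a function that is
holomorphic in $\Omega$. The second component of $\vec R_2$ produces the denominators
$\nu+\overline{z(\sigma)}+\kappa_1^2$. Their real parts are positive by \eqref{eq:nu}, so this
component also gives a holomorphic function. The first component leaves
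\begin{equation}\label{eq:cauchy}
0\approx\int_0^{\sigma_0}\frac{\sigma^{n-2}J(z,\sigma)}{z-z(\sigma)}\,d\sigma,\qquad
J(z,\sigma)=\int_{S^{n-2}}d(\sigma\vartheta)\,T\big(k(z),k'(\sigma\vartheta)\big)\,d\vartheta .
\end{equation}
Here $S^{n-2}$ is the unit sphere of $e^\perp$, which consists of two points if $n=2$.

The Cauchy integral in \eqref{eq:cauchy} is holomorphic in $\Omega$ minus the vertical cut
$\{z(\sigma):\sigma\ge0\}$. This set is connected. So the integral agrees there with a
function that is meromorphic in all of $\Omega$, and its jump across the cut is zero. By the
Plemelj formula,
\begin{equation}\label{eq:jump}
J(z(\sigma),\sigma)=0\qquad\text{for all small }\sigma>0\text{ and all small real }\xi .
\end{equation}

In \eqref{eq:jump} the two momenta have the same square. With $\zeta=\sqrt{z(\sigma)}$, the
factor $T(k,k')$ in the integrand is therefore $A(\zeta,k/\zeta,k'/\zeta)$. By
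Proposition~\ref{prop:opaque}, there is $m\ge0$ such that near $(\zeta_0,\omega,e)$
\[
A(\zeta,\eta,\eta')=(\zeta-\zeta_0)^m\,\tilde A(\zeta,\eta,\eta'),
\]
where $\tilde A$ is holomorphic and $\tilde A(\zeta_0,\cdot,\cdot)$ is not identically zero.
Divide \eqref{eq:jump} by $(\zeta-\zeta_0)^m$ and let $\sigma\to0$. Since $d(0)\ne0$ and
$k'(0)=\zeta_0e$, we get
\[
\tilde A\Big(\zeta_0,\ \zeta_0^{-1}\big(\sqrt{z_0-\xi^2}\;\omega+\xi\big),\ e\Big)=0
\]
for all small real $\xi\in\omega^\perp$. By analyticity the same holds for small complex
$\xi$. These parametrize a neighborhood of $\omega$ in $\Sigma$. So
$\tilde A(\zeta_0,\eta,e)=0$ for all $\eta\in\Sigma$ near $\omega$.

By rotation invariance, $\tilde A(\zeta_0,\eta,\eta')=0$ for $\eta$ near $\omega$ and real
$\eta'$ near $e$. By analyticity this extends to complex $\eta'$. This contradicts the choice
of $m$. Hence neither Case A nor Case B can occur.

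\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:2}]
Case A is the failure of Theorem~\ref{thm:1}. Case B is the failure of the alternative in
Theorem~\ref{thm:2}. It remains to prove the last assertion of Theorem~\ref{thm:2}.

Suppose that $\|u(t)\|_{L^2(\omega\cdot x>ct)}\to0$. Interpolation with the $H^1$ bound shows
that (i) fails. Let $\hat\varphi$ be smooth, with compact support in $\{2\omega\cdot k>c\}$.
By nonstationary phase, $e^{it\Delta}\varphi\to0$ in $L^2(\omega\cdot x\le ct)$. Hence
$\la u_+,\varphi\ra=\lim\la u(t),e^{it\Delta}\varphi\ra=0$. So (ii) fails too, which is
impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3}]
We may assume that $v_1=0$ and $v_2=|v|e$.

(a) Choose $\omega$ with $\omega\cdot e$ slightly larger than $\frac12$. Then
$\omega\cdot v_j^+<|v|$ for all $j$. Choose $c<|v|$ larger than all these numbers. Then (i) in
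Theorem~\ref{thm:2} fails, so (ii) holds.

(b) Suppose that $u$ is asymptotic to such a sum, with velocities $v_1^+,v_2^+$. Let $V$ be
the velocity of the center of mass. It is a positive multiple of $e$. Conservation of momentum
and energy gives $|v_j^+-V|=|v_j-V|$. Since $\|Q_2\|_2\le\|Q_1\|_2$, both of these distances
are at most $|v|-|V|$. Choose $\omega\ne e$ close to $e$. Then
\[
\omega\cdot v_j^+\le\omega\cdot V+|v|-|V|<|v| .
\]
For $c<|v|$ close to $|v|$, the mass in $\{\omega\cdot x>ct\}$ therefore tends to zero. This
contradicts Theorem~\ref{thm:2}.
\end{proof}

\begin{thebibliography}{RSS2}

\bibitem[AFS]{AFS} Abou Salem, W.~K., Fr\"ohlich, J., Sigal, I.~M. {\em Colliding solitons for
the nonlinear Schr\"odinger equation.} Comm. Math. Phys. 291 (2009).

\bibitem[Ag]{Ag} Agmon, S. {\em Spectral properties of Schr\"odinger operators and scattering
theory.} Ann. Scuola Norm. Sup. Pisa (4) 2 (1975).

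\bibitem[Aks]{Aks} Aks, S.~\O. {\em Proof that scattering implies production in quantum field
theory.} J. Math. Phys. 6 (1965).

\bibitem[BL]{BL} Berestycki, H., Lions, P.-L. {\em Nonlinear scalar field equations. I.
Existence of a ground state.} Arch. Rational Mech. Anal. 82 (1983).

\bibitem[Caz]{Caz} Cazenave, T. {\em Semilinear Schr\"odinger equations.} Courant Lecture
Notes 10, AMS, 2003.

\bibitem[Co]{Co} Combet, V. {\em Multi-existence of multi-solitons for the supercritical
nonlinear Schr\"odinger equation in one dimension.} Discrete Contin. Dyn. Syst. 34 (2014).

\bibitem[CS]{CS} Constantin, P., Saut, J.-C. {\em Local smoothing properties of dispersive
equations.} J. Amer. Math. Soc. 1 (1988).

\bibitem[CF]{CF} C\^ote, R., Friederich, X. {\em On smoothness and uniqueness of
multi-solitons of the non-linear Schr\"odinger equations.} Comm. Partial Differential
Equations 46 (2021).

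\bibitem[CMM]{CMM} C\^ote, R., Martel, Y., Merle, F. {\em Construction of multi-soliton
solutions for the $L^2$-supercritical gKdV and NLS equations.} Rev. Mat. Iberoam. 27 (2011).

\bibitem[DM]{DM} Duyckaerts, T., Merle, F. {\em Dynamic of threshold solutions for
energy-critical NLS.} Geom. Funct. Anal. 18 (2009).

\bibitem[KPV]{KPV} Kenig, C.~E., Ponce, G., Vega, L. {\em On unique continuation for nonlinear
Schr\"odinger equations.} Comm. Pure Appl. Math. 56 (2003).

\bibitem[Kh]{Kh} Khuri, N.~N. {\em Analyticity of the Schr\"odinger scattering amplitude and
nonrelativistic dispersion relations.} Phys. Rev. 107 (1957).

\bibitem[Ma]{Ma} Martel, Y. {\em Interaction of solitons from the PDE point of view.} Proc.
International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem[MM1]{MM1} Martel, Y., Merle, F. {\em Multi solitary waves for nonlinear Schr\"odinger
equations.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).

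\bibitem[MM2]{MM2} Martel, Y., Merle, F. {\em Description of two soliton collision for the
quartic gKdV equation.} Ann. of Math. 174 (2011).

\bibitem[MM3]{MM3} Martel, Y., Merle, F. {\em Inelastic interaction of nearly equal solitons
for the quartic gKdV equation.} Invent. Math. 183 (2011).

\bibitem[MM4]{MM4} Martel, Y., Merle, F. {\em Inelasticity of soliton collisions for the 5D
energy critical wave equation.} Invent. Math. 214 (2018).

\bibitem[Me]{Me} Merle, F. {\em Construction of solutions with exactly $k$ blow-up points for
the Schr\"odinger equation with critical nonlinearity.} Comm. Math. Phys. 129 (1990).

\bibitem[Mo]{Mo} Moutinho, A. {\em Collision of two solitons for 1d nonlinear Schr\"odinger
equation with the same mass.} Preprint, 2024.

\bibitem[P1]{P1} Perelman, G. {\em Asymptotic stability of multi-soliton solutions for
nonlinear Schr\"odinger equations.} Comm. Partial Differential Equations 29 (2004).

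\bibitem[P2]{P2} Perelman, G. {\em Two soliton collision for nonlinear Schr\"odinger equations
in dimension 1.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).

\bibitem[RSS1]{RSS1} Rodnianski, I., Schlag, W., Soffer, A. {\em Asymptotic stability of
$N$-soliton states of NLS.} Preprint, arXiv, 2003.

\bibitem[RSS2]{RSS2} Rodnianski, I., Schlag, W., Soffer, A. {\em Dispersive analysis of charge
transfer models.} Comm. Pure Appl. Math. 58 (2005).

\bibitem[Tao]{Tao} Tao, T. {\em A (concentration-)compact attractor for high-dimensional
non-linear Schr\"odinger equations.} Dyn. Partial Differ. Equ. 4 (2007); arXiv:math/0611402.

\bibitem[ZS]{ZS} Zakharov, V.~E., Shabat, A.~B. {\em Exact theory of two-dimensional
self-focusing and one-dimensional self-modulation of waves in nonlinear media.} Soviet Physics
JETP 34 (1972).

\end{thebibliography}

\end{document}
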